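# Kostant Root Systems and the Finiteness Conjecture for Homogeneous Einstein Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compact simply connected homogeneous space whose isotropy representation is multiplicity free and which carries a nonconstant circle of invariant Riemannian Einstein metrics. This disproves the Finiteness Conjecture of Böhm, Wang and Ziller. The space is a torus bundle over a product of flag manifolds whose Kostant root systems are of type $A$. The transitive group is a semidirect product of a finite abelian group and a product of special unitary groups.

## Introduction

The isotropy summands of a flag manifold are indexed by its positive Kostant roots, [Ko]. Dimitrov and Fioresi, [DF], axiomatized Kostant root systems and listed them as quotients of root systems. Cuntz and Mühlherr, [CM], proved that in rank at least 2 these quotients exhaust, up to equivalence, the irreducible generalized root systems. The lists had been compiled earlier by Graev, [G1], with a geometric purpose: the Einstein equation of a flag manifold is a system of Laurent polynomials built from the relations $\alpha+\beta=\gamma$ among Kostant roots.

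The central question about such systems is the *Finiteness Conjecture* of Böhm, Wang and Ziller, [BWZ]. It asserts that if the isotropy representation of a compact homogeneous space $G/H$ consists of pairwise inequivalent irreducible summands, then the Einstein equations have only finitely many real solutions. The set of invariant Einstein metrics of unit volume is compact, [BWZ]. Graev, [G2], and Bettiol and Friedman, [BF], bounded the number of isolated solutions by means of Newton polytopes. Finiteness holds for generic structure constants and for generalized Wallach spaces, see [BF]. The survey [BK] records that no compact homogeneous space was then known to carry infinitely many non-isometric invariant Einstein metrics of unit volume and positive scalar curvature.

**Main Theorem.** *There exist a compact Lie group $G$ and a closed subgroup $H$ such that:*

1. *$G/H$ is connected and simply connected;*
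2. *the isotropy representation is a sum of pairwise inequivalent irreducible representations;*
3. *$G/H$ carries a real-analytic family of $G$-invariant Riemannian metrics with Einstein constant $1$, parametrized by a circle and containing uncountably many isometry classes.*

The conjecture does not require $G$ to be connected, and our $G$ is not. We do not settle the conjecture for connected groups or for flag manifolds themselves. The example is very large, and we do not estimate its dimension.

Here is an outline. We couple many flag manifolds through a torus and look for solutions whose coefficients are rational functions on a circle. A torus exerts only a weak force on its base, while a rational solution must move arbitrarily far in the complex domain. This is resolved by an *amplifier*: a flag manifold with nested blocks whose metric moves far under an almost constant force. Amplifiers yield extremely accurate approximate solutions. We then split the error into pieces of bounded degree and remove each piece exactly.

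Section 1 translates the problem into one about weighted graphs, which we call networks. Section 2 constructs the amplifier. Section 3 shows how to remove an error of bounded degree. Section 4 constructs the approximate solutions, and Section 5 completes the proof.

## 1. Networks

**1.1. Flag manifolds of type $A$.** The flag manifold $SU(n)/S(\prod U(n_i))$ has *blocks* of sizes $n_i$ and Kostant roots $\alpha_{ij}=\varepsilon_i-\varepsilon_j$. An invariant metric is given by numbers $x_{ij}=x_{ji}$. Suitably normalized, its Ricci eigenvalues are given by (see [Ar])
$$x_{ij}\,\mathrm{Ric}_{ij}=2(n_i+n_j)+\sum_{l\ne i,j}n_l\,\frac{x_{ij}^2-(x_{il}-x_{jl})^2}{x_{il}x_{jl}}.\tag{1.1}$$
The numbers $-n_in_j\mathrm{Ric}_{ij}$ are the derivatives of $\sum_{i<j} n_in_j\mathrm{Ric}_{ij}$ with respect to $\log x_{ij}$. In particular, the Jacobian of $\mathrm{Ric}$ in these variables is self-adjoint.

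If $x_{ij}=|t_i-t_j|$, the right side of (1.1) is $2n_i+2n_j$ plus four times the total size of the blocks between $i$ and $j$. This gives the Kähler–Einstein metrics of [AP].

A *cloud* is a set of $N$ blocks of size 1 whose permutations preserve the metric. Its *cloud form* is the squared norm of the projection to the span of the roots inside the cloud.

**1.2. Definitions.** The labels below are nowhere vanishing functions of a parameter $t$.

**Definition 1.1.** A *flag node* consists of block sizes, labels $x_{ij}$, and weights $b,d$. It determines a quadratic form $Q$ by
$$Q(\alpha_{ij})=x_{ij}^2(b\,\mathrm{Ric}_{ij}-d).$$
The node comes with linearly independent forms $C$, its *terminals*, such that $Q=\sum Q_CC$. Each terminal is the square of a rational linear form or a cloud form. The *label* of $C$ is
$$M=\sum_{i<j}n_in_j\,C(\alpha_{ij})\,x_{ij}^{-2}.$$
A *circle node* has a label $z$ and a weight $\delta$.

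A *network* is a finite set of nodes together with edges, of weights $c$, joining terminals to circle nodes. The *demands* of a terminal and of a circle node are
$$q=Q_C-\sum cz,\qquad s=\delta z^{-1}-\sum cM,$$
summed over the incident edges. The network is *exact* if all demands vanish. Weights are positive unless stated otherwise.

For a set $Z$ of circle nodes, $|Z|$ denotes the sum of their weights.

**Definition 1.2.** A network is *light* if there is a family of sets of circle nodes, called *homes*, with the following properties.

1. Any two homes are nested or disjoint, chains have at most five members, and the set of all circle nodes is a home.
2. Every flag node without a cloud has a home $Z$ which contains its neighbours and satisfies $d>10^4|Z|$.
3. All clouds have the same size $N=2^\mu$. The set $Z_c$ of neighbours of cloud terminals meets no home but the largest, and is not joined to other terminals of nodes with a cloud. The remaining neighbours of those nodes lie in a home $Z_1$, and $N|Z_1|<|Z_c|<10^{-4}Nd$ for each such node.

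**1.3. From networks to homogeneous spaces.**

**Theorem 1.3.** *Suppose that an exact light network has rational weights and positive labels. Then it defines a family of invariant metrics with Einstein constant 1 on a space $G/H$ satisfying (1) and (2) of the Main Theorem.*

*Proof.* Scale the weights to be large integers divisible by $12(N-1)$, and replace the labels $x$ of each flag node by $(d/b)x$. Let $U=\mathbb F_2^r$ with $r$ large.

The base will have $2^rd$ factors $f$ for each flag node. The torus will have $2^r\delta$ orthogonal directions $\chi$, of squared length $z$, for each circle node. Let the rational linear form $\omega_{f\chi}$ describe the curvature of the direction $\chi$ on the factor $f$. By O'Neill's formulas ([Be, Ch. 9], [WZ]), and after normalizing $z$, the diagonal Einstein equations are
$$x_{ij}^2(\mathrm{Ric}_{ij}-1)=\sum_\chi z_\chi\,\omega_{f\chi}(\alpha_{ij})^2,\qquad z_\chi^{-1}=\sum_f\sum_{i<j}n_in_j\,\omega_{f\chi}(\alpha_{ij})^2x_{ij}^{-2}.\tag{1.2}$$
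They follow from exactness if two conditions hold for each flag node and each circle node. First, $\sum_\chi\omega_{f\chi}^2=(d/b^2)\sum cC$ for every $f$. Second, all $\chi$ receive the same contribution in the second equation.

*Characters.* For each home $Z$ choose an $\mathbb F_2$-space $V_Z$ of cardinality between $16|Z|$ and $32|Z|$, with two exceptions. The space $V_{Z_1}$ has cardinality between $32|Z_c|/(N-1)$ and twice that. The largest space $V$ is enlarged, if necessary, to contain $V_{Z_1}\oplus\mathbb F_2^\mu$.

We embed these spaces according to the inclusions of homes. We also assign to the circle nodes disjoint sets $S_z$ of $\delta$ nonzero vectors, with $S_z\subset V_Z$ for $z\in Z$. For $z\in Z_c$ take $S_z=S_z'\times(\mathbb F_2^\mu\setminus0)$ with $S'_z\subset V_{Z_1}$.

Treat the homes in depth-first order, beginning with $Z_1$. By averaging, each new subspace can be chosen so that its proportion of used nonzero vectors is at most that of its parent. Chains are short, so the proportion stays below $1/2$ and the process can be completed.

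Let $\Gamma$ be the group dual to $V\times U$. The directions of the node $z$ are the characters in $S_z\times U$.

*Orbits.* Fix a complete flag $(U_i)$ in $U$. For a flag node with home $Z$, write
$$2^rd=12\,\#V_Z\sum_i a_i2^i,\qquad a_r\ge2,\quad a_i\in\{0,1\}\ \ (i<r).$$
Index its factors by $a_i$ groups of twelve $\Gamma$-orbits, each dual to $V_Z\times U_i$. A group with $i<r$ holds a share at most $2^{i-1-r}$ of the node. So it can be coupled to $S_z\times(U_i\setminus U_{i-1})$ alone, and the groups with $i=r$ even out the contributions.

In our networks a circle node meets at most three terminals of any one node. (In general, replace 12 and $10^4$ by larger constants.) Each required form is then a sum of twelve rational squares. We arrange these in $12\times12$ circulant blocks of orbits and characters, and put $\omega_{\gamma f,\chi}=\chi(\gamma)\omega_{f\chi}$.

For a node with a cloud, take $Z=Z_1$ and let the dual of $\mathbb F_2^\mu$ permute the cloud simply transitively. For a character with component $\psi\ne0$ in $\mathbb F_2^\mu$, use multiples of the linear form with values $\psi$ on the cloud. The squares of these forms add up to $N$ times the cloud form, and they contribute equally to (1.2).

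*Isotropy.* Let $G_0$ be the product of the special unitary groups. Let $H_0$ be the connected kernel of the map from the isotropy group of the base onto the torus. Put $G=\Gamma\ltimes G_0$ and $H=\Gamma\ltimes H_0$. Then $G/H=G_0/H_0$ is simply connected.

The vertical summands are distinct characters of $\Gamma$. If $\alpha\neq\pm\beta$ are Kostant roots of the base, then $\alpha$ and $\alpha\pm\beta$ are nonzero and supported on at most two factors. On an orbit, such a vector involves at least half of the characters in $V_Z\times U_i$. The curvature forms involve at most one sixteenth of them. Hence these vectors do not vanish on the centre of $H_0$.

The root modules are therefore nontrivial, irreducible and pairwise inequivalent under $H_0$. This proves (2). By Schur's lemma, (1.2) is the whole Einstein equation. ∎

**1.4. Rational labels.** The parameter will run over a circle $|t|=R$, with $R$ large and rational. A rational function $\varphi$ with poles in a fixed disc and real value at $\infty$ defines the real function $2\operatorname{Re}\varphi-\varphi(\infty)$ on the circle. We identify the two. Its *mean* is $\varphi(\infty)$, its *degree* is that of $\varphi$, and its *size* is $\max_{|t|=3}|\varphi|$.

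These functions form a ring. On functions of bounded degree and size, the product differs from the product of the $\varphi$'s by $O(R^{-2})$.

A *unit* is a rational function $g$ with $g(\infty)=1$. As a label it stands for the positive function $|g|^2$, which differs from $g$ by $O(R^{-2})$ under our identification. It is *rational* if its zeros and poles lie in $\mathbb Q(i)$. For a divisor $E$, $L(E)$ is the space of functions with poles bounded by $E$.

The *tensor* and the *volume* of a network are
$$T=\sum q\otimes M-\sum z\otimes s,\qquad \mathrm{vol}=\prod x_{ij}^{2dn_in_j}\prod z^\delta ,$$
where the tensor product is over $\mathbb R$. The tensor does not depend on the edges. Put $\mathcal D(f\otimes m)=2f'm+fm'$, the derivative being taken in $\arg t$. The gradient property in 1.1 gives
$$\mathcal DT=-(\log\mathrm{vol})'.\tag{1.3}$$

Put $y=1/t$. If $h=h_0+2\operatorname{Re}\varphi$ with $\varphi(\infty)=0$, then
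$$\mathsf S(h)=2\operatorname{Im}(t\varphi\otimes y-\varphi\otimes1)+h_0R^2\operatorname{Im}(\bar y\otimes y)\tag{1.4}$$
satisfies $\mathcal D\mathsf S(h)=h$. The mean of $\mathcal D(f\otimes m)$ is $O(R^{-2})$, so $\mathsf S\mathcal D$ is bounded uniformly in $R$.

## 2. The amplifier

**2.1. Statement.**

**Proposition 2.1.** *There is a holomorphic function $a$ near $[0,1]$ with $aa'\neq0$, $a(0)>0$ and $\operatorname{Re}a(1)^2<0$, such that the first zero of $\operatorname{Re}a^2$ is simple and the following holds.*

*For arbitrarily large $N=2^\mu$ there is a flag node with $b=d=1$, total size $O(N)$, and a cloud of size $N$. Its labels are holomorphic and nonzero for $\tau$ in a fixed neighbourhood of $[0,1]$ and $|e_0|,|e_1|\le N^{-10}$. They are positive for $\tau=0$ and real $e_0,e_1$. Moreover:*

1. *At the cloud terminal, $Q_C=q_0(1+O(N^{-1/4}))$ and $M=M_0(1+O(N^{-1/4}))$, where $q_0,M_0>0$ and $q_0M_0\asymp N(\log N)^{-5}$.*
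2. *At every other terminal $Q_C$ is a positive multiple of $e_0$, except that $e_1$ is added at one terminal, the output.*
3. *The label of the output is a constant times $a(\tau)^2(1+o(1))$.*

**2.2. Towers.** Consider a flag manifold with an involution of its blocks. It has a *level* 0 of total size $n_0$, and for $1\le j\le g$ a pair of exchanged blocks $P_j^\pm$ of size $n_j$. Put $k_j=n_j/n_{j-1}$.

For a block $r$ of level $i<j$, write $\log x(r,P_j^\pm)=u_{rj}\pm\xi_{rj}$. Substitute
$$\begin{gathered}x(P_j^+,P_j^-)=n_jx_j,\qquad e^{u_{r,i+1}}=n_iy_r,\\ u_{rj}-u_{r,j-1}=k_{i+1}\cdots k_{j-1}\sigma_{rj},\qquad \xi_{rj}=\epsilon_{i+1}\cdots\epsilon_jw_{rj},\qquad \epsilon_j^2=k_j\beta_j.\end{gathered}$$
For each $j$, one $w_{rj}$ with $r$ of level $j-1$ is normalized to 1. The *variables of index $j$* are $x_j,\beta_j,w_{rj},\sigma_{rj}$, and the $y_r$ of level $j-1$.

We rescale the equations $\mathrm{Ric}=1$ accordingly. The odd part of $\mathrm{Ric}(r,P_j^\pm)$ is divided by $\epsilon_{i+1}\cdots\epsilon_j$. For $j\ge i+2$, the difference of the even parts for $j$ and $j-1$ is divided by $k_{i+1}\cdots k_{j-1}$.

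**Lemma 2.2.** *The rescaled equations are analytic at $k_1=\dots=k_g=0$. Take an equation for two blocks of levels at most $j$, or the even equation for the levels $j,j+1$. Its derivative in a variable of index $l$ is divisible by $k_{j+1}\cdots k_l$. Here $l>j$ in the first case and $l>j+1$ in the second.*

*Proof.* Let a single $k_l$ tend to 0. The blocks of level at least $l$ form a cluster whose size and mutual distances are $O(k_l)$. For $r$ outside the cluster, $\log x(r,\cdot)$ varies on it by $O(\sqrt{k_l})$.

By (1.1), all Ricci eigenvalues stay bounded, and $\mathrm{Ric}(r,\cdot)$ varies on the cluster by $O(\sqrt{k_l})$. The cluster contributes $O(k_l)$ to the equations outside it.

Exchanging all pairs in the cluster changes the sign of $\epsilon_l$ and nothing else. So odd quantities are divisible by $\epsilon_l$, and even ones are analytic in $k_l$ and $\beta_l$. Applying this to each $l$ gives all the assertions. ∎

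We now describe the equations at $k=0$. A *particle* is a block of size zero. Let $H_{j}$ be the Jacobian, in logarithmic variables, of the equations of a particle among the levels at most $j$. Let $\eta_j$ be the vector with entries $\sqrt{n_r/n_j}\,\xi_{rj}$, and let $B_j=|\eta_j|^2$ be the sum of their squares. Then (1.1) gives
$$x_j=4(1-B_j),\qquad (H_{j-1}+4/x_j)\,\eta_j=0.\tag{2.1}$$
Suppose a particle has distances $y_\pm$ to $P_j^\pm$ and rescaled displacement $\zeta$ from their centre. Its equations are
$$\begin{gathered}\frac1{y_\pm}\Big(4+\frac{y_\pm^2-y_\mp^2-x_j^2}{x_jy_\mp}-|\zeta\mp\eta_j|^2\Big)=1,\\ H_{j-1}\zeta+\frac{2(\zeta-\eta_j)}{y_+}+\frac{2(\zeta+\eta_j)}{y_-}=0.\end{gathered}\tag{2.2}$$
The next pair sits at a solution with $y_\pm=y_j$ and $\zeta=0$.

The $\sigma$'s occur only in their own equations. These are triangular, and the diagonal eigenvalues are the even eigenvalues of the $H_{j-1}$ increased by $4/y_j$.

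Linearizing (2.2), we find that $H_j$ consists of three parts:

- one new even eigenvalue;
- the eigenvalues of $H_{j-1}$ other than $-4/x_j$, increased by $4/y_j$;
- a $2\times2$ block with diagonal $(-1+4/x_j-x_j/y_j^2,\ 4/y_j-4/x_j)$ and off-diagonal product $8B_j/y_j^2$.

We take $\eta_{j+1}$ in the last block. With $a_j=4/x_j$ and $r=2+s=x_j/y_j$, the equations become
$$\begin{gathered}1-\frac1{a_j}=B_j=\frac{s^2}{2-s},\qquad a_{j+1}=\lambda a_j,\\ \lambda^2+\tfrac14B_jr\lambda=\tfrac14r^2(r-1)+\tfrac12B_j(r^2-2r+2).\end{gathered}\tag{2.3}$$

**2.3. The limit recursion.** The solution $s=0$, $a_j=1$ is the limit of the Kähler–Einstein metric. There the new eigenvalues of $H_j$ are $0,1,-1$. Near it $\lambda=1+s+O(s^2)$, so
$$a_j-1=\tfrac12(a_{j+1}-1)^2+\cdots.$$

**Lemma 2.3.** *This germ of backward orbits $(a_g,a_{g-1},\dots)$ can be continued along a path from $a_g=1$ to a point with $\operatorname{Re}a_g^2<0$. Along the path, $a_{g-i}\to1$ doubly exponentially. The $B_j$ are positive just after the start and never vanish afterwards.*

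*Proof.* For $0<s<1$ the positive root $\lambda$ exceeds 1. So forward orbits with $s>0$, starting arbitrarily near 1, sweep out the interval $1<a_{g-2}\le35/27$.

At the next step take the negative root $s$, which runs from $0$ to $-4/5$. At $s=-4/5$ we have $B=8/35$ and $\lambda<3/7$. Hence $a_{g-1}$ reaches $5/9$ on the way.

There $B_{g-1}=-4/5$ and $s=(2\pm6i)/5$. Up to conjugation, the two roots are $\lambda\approx1.07+1.33i$ and $\lambda\approx-0.59-1.09i$. Both have $\operatorname{Re}\lambda^2<0$. A small perturbation of the path avoids branch points and zeros of the $B_j$. ∎

The level 0 constructed below has a simple eigenvalue $-1$, and all its other eigenvalues exceed $-1/2$. We need the following along the path:

- $da_{j+1}/ds\ne0$;
- each $-4/x_j$ is a simple eigenvalue whose eigenvector admits our normalization;
- the equations for $\sigma$ are nondegenerate.

These conditions are analytic and hold at the starting point. They are automatic except at boundedly many of the last levels. So we may assume them after perturbing the path, uniformly in $g$.

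We parametrize the path analytically by $\tau\in[-1,1]$, with all $B_j>0$ at $\tau=0$, and put $a=a_g$. A generic choice has the properties required of $a$.

**2.4. The level 0.** Let a cloud have internal distance $\ell$, and let $Q$ be $F$ times the cloud form. By (1.1), the cloud acts as one block of size $N$, except that a term $-\kappa/x^2$ is added to each Ricci eigenvalue involving it. Here $\kappa=(N-1)\ell+(1-1/N)F$. Its own equation is
$$\frac{N+2}{\ell}+\ell\sum_r\frac{n_r}{x(r,\mathrm{cloud})^2}-\frac{2F}{\ell^2}=1.$$
We pass to the limit $N\to\infty$ with real relative sizes, and call $f=F/N^2$ the *force*. All metrics are invariant under the involution.

**Lemma 2.4.** *There is an Einstein metric of this kind, together with a symmetric particle, such that:*

1. *The particle's Jacobian has a simple odd eigenvalue $-A$ with $A=1$. Its other eigenvalues exceed $-1/2$, and its even part is invertible.*
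2. *The Jacobian of the Einstein equations has a one-dimensional kernel, along which $A$ and the label of the cloud terminal have nonzero derivatives. Consequently, $A$ and the sizes determine the metric and $f$ by a nondegenerate system.*
3. *At $A=1$, the force $f$ and the determinant $\psi$ of that Jacobian define a submersion of the sizes. For two of the sizes, the ratio of the partial derivatives of $f$ is a quadratic irrational.*

*Proof.* Take a tower with one block at level 0, three pairs, and the cloud at level 4. Lemma 2.2 applies, with $B_1=B_4=0$. Let
$$k_4=\varepsilon^3,\qquad k_3=\varepsilon^2,\qquad k_2\asymp\varepsilon^7,\qquad k_1\asymp\varepsilon^{12}.$$
If $k_1$ and $\kappa$ are set to zero, the Kähler–Einstein metric is an exact solution. We expand about it, after eliminating $w$ and $\sigma$.

Use units $n_j=1$, and put $\gamma=\sum_r n_rx(r,P_j^\pm)^{-2}$, summed over the levels below $j$. Thus $\gamma\approx k_j/2$ for $j>1$, and $\gamma\approx k_1/4$ for $j=1$. Let $\omega$ be the total size inside the $j$-th pair. Let $\log y$ and $v$ be the weighted mean and variance of $\log x(P_j^\pm,\cdot)$ over the blocks inside. So $v\approx k_{j+1}B_{j+1}/2$. Put $r=2+s_j=x/y$.

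The equation of the pair, the weighted average of the equations between the pair and the blocks inside, and the odd equation read
$$\begin{aligned}x&\approx4+\gamma x^2-4B_j+\omega r^2,\\ x&\approx r(4+2\omega-B_j)(1+v/2)+\gamma x^2/r-r^2(1+\kappa/x),\\ 1+s_{j-1}&\approx(4+2\omega r)/x.\end{aligned}$$
The term $\kappa\approx2k_4$ is present only for $j=3$. Writing $\Delta_j$ for the deviation of $B_j$ from its Kähler–Einstein value, we get
$$\begin{gathered}\Delta_j\approx\tfrac12s_j^2+(\omega+2k_j)s_j-k_{j+1}\Delta_{j+1}+\tfrac12\kappa,\qquad s_{j-1}\approx\Delta_j-\tfrac12\omega s_j\qquad(j=2,3),\\ \Phi:\approx s_1^2-2k_2\Delta_2+2k_1=0\qquad(j=1).\end{gathered}$$

Three facts control the omitted terms. They are analytic and vanish at the Kähler–Einstein solution. In the first and third equations, the blocks inside enter with the factor $\omega$. In the averaged equation, the terms $n_pn_{p'}x(p,p')^{-1}\sinh(\cdots)$ cancel by antisymmetry. So there the blocks inside enter only through their means, their higher moments, and their mutual distances, and the last carry the factor $\omega^2$.

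Omit the equation $\Phi=0$, and use $s_3=O(\varepsilon^3)$ as a parameter. Primes denote derivatives in $s_3$. We obtain successively
$$\Delta_3=k_4+O(\varepsilon^4),\qquad \Delta_3'=2k_3+O(\varepsilon^3),$$
$$s_2=\Delta_3+O(\varepsilon^5),\qquad s_2'=\Delta_3'-\tfrac12k_4+O(\varepsilon^4),$$
$$\Delta_2=\tfrac12s_2^2+k_3(2s_2-\Delta_3)+O(\varepsilon^7),\qquad s_1=\tfrac12s_2^2+k_3(s_2-\Delta_3)+O(\varepsilon^7).$$
The last two errors have derivatives $O(\varepsilon^6)$. Thus $s_1\sim k_4^2/2$ and $s_1'\sim\frac34k_4\Delta_3'$, and
$$\Phi=\tfrac14k_4^4-2k_2k_3k_4+2k_1+O(\varepsilon^{13}),\qquad \Phi'=\big(\tfrac34k_4^3-2k_2k_3\big)\Delta_3'+O(\varepsilon^{12}).$$

For the particle, take one more point of the cloud. In a Kähler–Einstein metric, sliding a particle along the line is an eigenvector with eigenvalue exactly $-1$. Hence $A=1+s_3(1+o(1))+O(k_4)$, and $A=1$ determines $s_3=O(\varepsilon^3)$.

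The other eigenvalues are close to nonnegative integers. The only small even one is the derivative of the averaged equation in $s_3$ up to $O(k_4)$, so it has exact order $k_3$. This proves (1).

The equations $\Phi=\Phi'=0$ have a nondegenerate solution with $k_2\sim\frac38\varepsilon^7$ and $k_1\sim\frac14\varepsilon^{12}$. There $B_2,B_3>0$, so the metric is real and positive. The kernel is tangent to our curve. Along it $A'\sim1$, and the cloud label, which is asymptotically proportional to $y_3^{-2}$, has nonzero derivative.

The force enters through the gradient of the cloud label. By self-adjointness it is transverse to the image of the Jacobian. This proves (2) and the first part of (3).

Finally, $n_0\partial\Phi/\partial n_0$ and $n_3\partial\Phi/\partial n_3$ both have exact order $k_4^4$. So the ratio of the two partial derivatives is nonzero and tends to 0 with $\varepsilon$. We fix a small $\varepsilon$ for which it is a quadratic irrational. ∎

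**2.5. Proof of Proposition 2.1.** Take the whole manifold of Lemma 2.4 as level 0, and put $g$ pairs at its particle, with $n_g=1$. We prescribe $x_g=4/a(\tau)$ and treat $f$ as an unknown. The letter $K$ denotes bounds of the form $\exp(g^{O(1)})$ which do not depend on the $k_j$.

*Existence.* In the limit solution, each $w_{rj}$ is a product of at most $g$ bounded factors. If $\sigma_{rj}$ is given the weight $j-1-i$, its equation is a polynomial of at most that weight. So the limit solution is bounded by $K$. By the maximum principle on $|k_j|=1/K$, the rescaled equations are bounded by $K$ on a polydisc of radius $1/K$ about it.

Eliminate $w$, $\beta$ and $\sigma$ in increasing order of the index. What remains is (2.3) and the system in Lemma 2.4(2), which are triangular in decreasing order. So the Jacobian determinant is at least $1/K$, and the inverse Jacobian is bounded by $K$. The implicit function theorem gives a solution within $K\max k_j$ of the limit.

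Let $k\approx\exp(-g^C)$, with $C$ large and $1/k$ an integer. Choose $J=g-O(\log g)$ so that the limit solution is within $k^2$ of the constant one at all indices up to $J+1$. Put
$$k_j=k\quad(2\le j\le J),\qquad k_j=k'\quad(j>J).$$
Here $k'=k^{O(1)}$ is much smaller than $k^2$ and than all $|B_j|/K$ for $j>J$ and $\tau$ near $[0,1]$. Finally take $N=2^\mu\asymp n_1^{3/2}$. Then
$$k_1\asymp N^{-1/3},\qquad K=N^{o(1)},\qquad k^J=N^{-2/3+o(1)}.$$

*Variation.* Assign to the index $j$ the even equation for the levels $j,j+1$, and the other equations whose deeper block has level $j$. Include level 0 and $f$ in the index 1. For $j\le J$ the diagonal blocks of the Jacobian are invertible.

The block $(j,l)$ with $l>j$ is $O(Kk^{l-j})$. This follows from Lemma 2.2, together with the fact that the limit equation $B_j=s^2/(2-s)$ is stationary at $s=0$. After weighting the index $j$ by $k^{-j}$, the Jacobian is therefore triangular up to $O(Kk)$.

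The variables of index $J+1$ have $\tau$-derivative $O(Kk)$, and deeper ones enter with the factor $k'$. Hence the variables of index $j\le J$ have $\tau$-derivative
$$O(Kk^{J+2-j}).\tag{2.4}$$

*The labels are single valued.* We must show that no $B_j$ vanishes for $\tau$ near $[0,1]$. At $k'=0$ the recursion (2.3) holds for $j>J$, whatever the other ratios are. So this case follows from the choice of $k'$.

At $\tau=-1$ and $k_1=0$ the pairs carry their Kähler–Einstein metric, for which $B_j\sim2k$ when $2\le j\le J$, and $B_1=0$. The first two equations in the proof of Lemma 2.4 give $B_1\sim ck_1$ with $c>0$. Indeed, $4\gamma$ and the square of the even displacement both enter with a positive sign.

By (2.4) these asymptotics persist for all $\tau$. So the square roots $\epsilon_j$ are holomorphic, and they are real at $\tau=0$.

*The force.* Let $X$ be the metric on level 0. The pairs enter its equations additively, with total weight $O(k_1)$. Their even displacements from the particle, and the squares of their odd displacements, are $O(Kk_1)$. By Lemma 2.2 and (2.4), the equations take the form
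$$\mathcal E(X,f)=\varrho,\qquad \partial_\tau\varrho=O(Kk_1^2k^J).$$
Here $\mathcal E$ includes the first-order effect of the total weight of the pairs, placed at the particle determined by $X$.

Let $\psi=\det\partial_X\mathcal E$. Differentiating and using transversality, we get
$$|\partial_\tau f|\le K\big(|\psi|_{\tau=0}+k^J+k_1^2\big)k^J.$$
If $\psi=O(k_1^2)$ at $\tau=0$, this is at most $N^{-4/3+o(1)}$.

By Lemma 2.4(3), there are real sizes for which $f=\psi=0$ at $\tau=0$. Round them to integers. A quadratic irrational is badly approximable. So by changing two sizes by integers of order $(\log N)^{O(1)}$ we can achieve $Nf\asymp(\log N)^{-5}$, with $f>0$. The bound on $\psi$ is preserved. This proves (1).

*The other terminals.* Add $e_0I+e_1C_{\rm out}$ to $Q$. Here $I$ is a positive definite form on the block coordinates, with the cloud counted as one block, which is invariant under all the exchanges. The form $C_{\rm out}$ is the square of the difference of the coordinates $P_g^\pm$. These terms preserve the symmetries used in Lemma 2.2 and are too small to affect the estimates.

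Choose even and odd terminals which include $C_{\rm out}$, span the invariant forms, and have $I$ in the interior of their cone. The output label is $4x_g^{-2}(1+o(1))$. This proves (2) and (3). ∎

## 3. Exact completion

**3.1. Statement.** We use two small flag nodes, whose labels are units times an Einstein metric.

- A *sphere* has blocks $(1,1)$ and $x=4g$. We normalize its terminal so that $Q_C=bg-dg^2$ and $M=g^{-2}$.
- A *triangle* has blocks $(2,1,1)$ in some order and $x_{ij}=\frac{22}9(n_i+n_j)g_{ij}$. This is the non-Kähler Einstein metric of [Ar]. Its terminals are the squares of the three coordinates.

In both cases each $Q_C(\infty)$ is a positive multiple of $b-d$. We write $T^0(\nu)$ for the tensor of a node $\nu$ with $(b,d)=(1,0)$.

**Definition 3.1.** A *$\lambda$-stock* is a finite set of spheres, triangles and circle nodes whose labels are rational units converging as $R\to\infty$. We require that, for some $\rho\in(\frac12,1)$ and some weights $b>d=1$, the limit labels have no zeros or poles in $|t|\ge\rho$ and satisfy there:

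1. $|z-1|<\lambda$ for every circle node;
2. $|(t-\zeta)(Q_C-Q_C(\infty))|<\lambda Q_C(\infty)$ for every terminal and some $\zeta$ with $|\zeta|=\rho$;
3. $\sum_CQ_C(\infty)\sup|M|<\lambda$.

**Proposition 3.2.** *There is an absolute constant $\mu_0$ with the following property. For all $k$ and $\lambda>0$ there are $\beta>0$, $C$, and finitely many $\lambda$-stocks whose labels have zeros and poles of order at most $\mu_0$, such that the following holds for large $R$.*

*Suppose we are given at most $k$ terminals. Their labels and demands have degree at most $k$, poles in $|t|\le1$, and the form $M=1+\beta f$ and $q=c(1+\beta f')$, with $0<c\le1$ and $f,f'$ of size at most 1. Suppose that $\mathcal D(\sum q\otimes M)=0$.*

*Then they can be completed to an exact network by one of the stocks and by new nodes labelled by rational units. All weights are at most $C$ in absolute value. They are nonnegative, except possibly on the stock and on the edges inside it. The given terminals and the new flag nodes are joined only to new circle nodes. Each new flag node has $d$ greater than $10^4$ times the total weight of the new circle nodes.*

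In 3.2–3.4 we work in a local model. *Fixed* zeros and poles lie in $|t|<1$. The *variable* points $c_1,\dots,c_k$ are close to 1, and $w=\prod(t-c_j)/(t-q_j)$ with distinct fixed $q_j$. Let $\mathcal A$ be the ring of functions with fixed poles, and put
$$\mathcal B=\mathcal A\otimes\mathcal A,\qquad X=w\otimes1,\qquad Y=1\otimes w.$$
The *polar part* of a function is its class modulo $\mathcal A$. All statements are uniform for $R$ large and the $c_j$ close to 1, depending on the finitely many choices made.

**3.2. Convexity.**

**Lemma 3.3.** *Let $R=\infty$ and $p\in\{1,2\}$. Let $r$ be an invertible jet at $t=1$, possibly of length 0. Let $P$ be the affine space of functions in $\mathcal A$ with mean 1 and jet $r^p$.*

1. *Every element of $P$ is a convex combination of powers $g^p$ of fixed units with jet $r$.*
2. *For large $E$, each such $g^p$ is an interior point, in $P\cap L(pE)$, of the convex hull of the powers of nearby units in $L(E)$ with jet $r$.*

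*Proof.* Let $P_0=P-P$. For $h\in P_0\cap L(E)$, the function $g^p$ is the average of $(g+\lambda h)^p$ over a small regular pentagon of values of $\lambda$. Varying the five weights moves the average by complex multiples of $h$ if $p=1$, and of $gh$ and $h^2$ if $p=2$. These span $P_0\cap L(pE)$ for large $E$. This proves (2).

Units with jet $r$ exist: approximate the exponential of an interpolating function. The hull in (1) is open for the supremum norm on $|t|\ge1$. For $p=2$ this follows from
$$g^2+h=\tfrac12\sum_\pm\big(g+(1\pm i)h/2g\big)^2.$$
If the hull is not $P$, some nonzero continuous complex functional $\ell$ on $P_0$ has $\operatorname{Re}\ell$ bounded above on it. For $h\in P_0$, the function $ge^{\lambda h}$ is a limit of units with jet $r$. So the entire function $\ell(g^pe^{p\lambda h}-g^p)$ of $\lambda$ is constant. Hence $\ell(g^ph)=0$ for all $h$, a contradiction. ∎

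Being an interior point is an open condition. It survives for large $R$, and when zeros and poles are moved slightly. We therefore choose all new zeros and poles rational, simple, and distinct from the earlier ones. A pole is reused only to span a given space.

Each function below arises from such choices by an absolutely bounded number of products, derivatives and spanning steps. Longer products have factors with disjoint divisors. This gives the constant $\mu_0$.

Lemma 3.3 also yields *linear kernels*. Given a finite-dimensional space $L$ and a bounded set of its functions of mean 1, there are units $g_i$ and linear functionals $\ell_i$ such that
$$f=\sum\ell_i(f)g_i^p\qquad(f\in L),$$
with $\ell_i\ge0$ on the bounded set. To see this, apply the lemma to $1\pm\Lambda h$, where $\Lambda$ is large and $h$ runs over a basis of the functions of mean 0.

**3.3. Spanning.** Let $\mathcal V(L)$ be the sum of the spaces $X^iY^j(L\otimes L)$ with
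$$-5\le i\le20,\qquad -10\le j\le20,\qquad i+j\ge-2.$$
A sphere or triangle is *admissible* if its units are $w^{a_e}g_e$, with $g_e$ fixed, $a_e\ge0$ and $\sum a_e\le5$.

**Lemma 3.4.** *For each finite-dimensional $L\subset\mathcal A$ there is a finite set $\mathcal F$ of admissible nodes such that every $T\in\mathcal V(L)$ with $\mathcal DT=0$ equals $\sum_{\mathcal F}a_\nu T^0(\nu)$, with $|a_\nu|\le C\|T\|$.*

*If only $\mathcal DT\in\mathcal A$, the same holds modulo $\mathcal B$. If $w=1$, the units may be taken arbitrarily close to 1.*

*Proof.* A sphere has $T^0=g\otimes g^{-2}$. Modulo such tensors, a triangle gives a combination of
$$P_1=\frac{g_1^3}{g_2g_3}\otimes g_1^{-2}-\frac{g_1g_2}{g_3}\otimes g_2^{-2}-\frac{g_1g_3}{g_2}\otimes g_3^{-2}$$
and its two cyclic shifts. The coefficients are proportional to a permutation of $(4,9,9)$. Hence $P_1$ itself is in the span.

The units $u_\pm=|1\pm c/t|^2$ have a constant sum $\gamma$. Replace $g_3$ by $g_3/u_+$, $g_3/u_-$ and $g_3$, with coefficients $1,1,-\gamma$. The first two terms of $P_1$ cancel. The third is multiplied by
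$$\gamma\,(\Delta u_+)^2\,\big((u_+u_-)^{-1}\otimes1\big),\qquad\text{where }\Delta u=1\otimes u-u\otimes1.$$

Let $I\subset\mathcal B$ be the ideal generated by the real and imaginary parts of $\Delta y$. Three values of $c$ give generators of $I^2$. Both units and their squares span $\mathcal A$. Taking $(a_1,a_2,a_3)=(0,5-a,a)$, we obtain $X^{2a-5}Y^{-2a}I^2$. So the span contains $X^iY^jI^2$ whenever $i\ge-5$, $j\ge-10$ and $i+j\ge-4$.

Now subtract from $T$ spheres with units $w^2g$, so that $T$ vanishes on the diagonal. As $\mathcal DT=0$, it then vanishes there to second order. Since $(X-Y)^2\in I^2$, we can reduce $T$ to $X^{-1}Y^{-2}T_0$ with $T_0\in\mathcal B$.

It remains to show that $T_0\in I^2$ with bounded coefficients. Taylor expansion gives $T_0\equiv\operatorname{Re}((h\otimes1)\Delta y)$ modulo $I^2$, with $h$ bounded and $hy$ real. Write $h=\varphi+\bar y\bar\psi$ with $\varphi,\psi$ holomorphic at $\infty$. Reality of $hy$ forces $h=\bar y\,(2\operatorname{Re}\psi-\psi(\infty))$. Finally,
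$$\operatorname{Re}((\bar y\otimes1)\Delta y)=-\tfrac12|\Delta y|^2\in I^2.$$

For the statement modulo $\mathcal B$, first subtract $\mathsf S\mathcal DT$. The last statement holds because only linear spanning was used. ∎

**Lemma 3.5.** *For every $\eta>0$ there are fixed units $\gamma$ and bounded positive weights $\pi_\gamma$ such that*
$$1+\sum\pi_\gamma\,\gamma\otimes\gamma^{-2}\in X^5Y^{10}\mathcal B,\qquad \sum\pi_\gamma\,\|\gamma^2\|\,\|\gamma^{-2}\|<\eta,$$
*where the norms are taken in $\mathcal A/w^{21}\mathcal A$.*

*Proof.* Both properties behave well under products. So it suffices to obtain divisibility by one linear factor of $X$ or $Y$. Write $1=e_0+e_1$, where $e_0$ vanishes to high order at 1 and $e_1(\infty)=0$.

For a factor of $Y$, use units $\gamma$ with constant jet $\lambda$ and average $e_0+\lambda e_1$. The condition becomes
$$\sum\pi\lambda^{-1}=\sum\pi\lambda^{-2}=\sum\pi\bar\lambda\lambda^{-2}=-1.$$
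These functions have distinct frequencies on $|\lambda|=\varrho$. So seven points of that circle give a solution with total weight $O(\varrho)$.

For a factor of $X$, let $1/\gamma$ have constant jet $\lambda$, and let $\gamma^{-2}$ have average $e_0+\lambda^2e_1$. The condition becomes
$$\sum\pi\lambda^{-1}=\sum\pi\lambda=\sum\pi\bar\lambda^2\lambda^{-1}=-1.$$
It is solved with small total weight by one small and one large circle.

In both cases the three sums can be varied freely. Lemma 3.3(2), for jets of length one, supplies the remaining directions. So the solution persists for nearby $R$ and $c_j$. ∎

**3.4. The local construction.** For a node $\nu$, let $\Theta'\nu$ be the sum of the nodes $\gamma\nu$ with weights $\pi_\gamma$, where $\gamma$ multiplies all the labels. Put $\Theta=1+\Theta'$. Modulo $\mathcal B$, the operators $\Theta$, $\Theta'$, $\Theta'^2$ multiply $T^0(\nu)$ by $0$, $-1$, $1$.

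Fix a large $L$ and the corresponding $\mathcal F$, omitting nodes which do not involve $w$. Fix also a set $\mathcal S$ of spheres $w^5g$ whose labels $M$ have polar parts with a large ball in their convex hull.

*Step 1: flag nodes.* With $b=d$, take
$$\Theta\nu\quad(\nu\in\mathcal F\cup\mathcal S),\qquad A\,\Theta'\nu+(A+a_\nu)\,\Theta'^2\nu\quad(\nu\in\mathcal F).$$
Add the multiple of $\Theta\nu_0$, where $\nu_0$ is the sphere $w^{-1}$, which removes $w$ from the volume. The $b$-part of the tensor is $\sum a_\nu T^0(\nu)$ modulo $\mathcal B$.

The $d$-part is a sum of terms $w^{2a}g^2\otimes w^{-2a}g^{-2}$. Replace $g^{\pm2}$ by their representatives in a fixed complement of $w^{21}\mathcal A$. This gives a tensor $T_1\in\mathcal V(L)$. Modulo $\mathcal B$, the difference lies in
$$w^{21}\mathcal A\otimes w^{-10}\mathcal A+w^{-5}\mathcal A\otimes w^{21}\mathcal A.\tag{3.1}$$
By (1.3), $\mathcal DT_1\in\mathcal A$. By Lemma 3.5, $T_1$ is a bounded term plus an affine function of $a$ of norm $O(\eta(A+|a|))$.

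For large $A$ and small $\eta$, Lemma 3.4 and the contraction principle give $|a_\nu|<A/2$ with $\sum a_\nu T^0(\nu)\equiv T_1$. The total tensor then lies in (3.1) modulo $\mathcal B$. Since $b=d$, all demands have mean $o(1)$. So do the left factors in the first summand of (3.1).

*Step 2: positive means.* Choose $\varepsilon$ much smaller than every $d$. Increase $b$ by $\varepsilon$ times the weights of $\Theta^2\nu$ for $\nu\in\mathcal F$, and of $\Theta\nu$ for the other $\nu$. All demands now have mean of order $\varepsilon$, and the tensor is unchanged modulo $\mathcal B$.

*Step 3: circle nodes.* We add circle nodes of total weight much less than $\varepsilon$. Let $r^{-1}$ run over a basis of invertible jets.

First take labels $w^{-5}/g$, where $g$ has jet $\pm r/\Lambda$. By Lemma 3.3, we can make the average of $g$ equal to $e_0$ plus a linear lift of its jet with mean 0. For such a family of weight $\delta$, the sum of the tensors $z\otimes z^{-1}$ is, modulo $\mathcal B$,
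$$\delta\big(\pm\Lambda\,w^{-5}r^{-1}\otimes w^5e_0+O(1)\big).$$
Use both signs, with weights $\delta_0+O(1/\Lambda)$, where $1/\Lambda\ll\delta_0\ll\varepsilon$. This cancels the means of the right factors in the second summand of (3.1). These nodes can also supply any bounded polar part through edges of weight $O(1/\Lambda)$. We call them the *reservoir*.

Next take labels $w^{10}g$ and $w^{-5}/g$, where $g$ has jet $r$. Modulo $\mathcal B$, their tensors are affine in $g$. By Lemma 3.3, families of arbitrarily small weight cancel any bounded set of directions with zero jet and zero mean. They do so exactly, in a space $L(E)$ containing their own functions.

Remove $w$ from the volume again by a circle node $w^{\pm1}$. What remains modulo $\mathcal B$ lies in $\mathcal V(L)$, is much smaller than $\varepsilon$, and has $\mathcal D$ in $\mathcal A$. By Lemma 3.4 we cancel it by changing $b$ on $\mathcal F$.

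The same change absorbs any further sufficiently small $T\in\mathcal V(L)$ with $\mathcal DT\in\mathcal A$. All the functions $1/z$ have polar parts bounded in advance, and we choose $\mathcal S$ accordingly.

**3.5. Proof of Proposition 3.2.** By compactness we may assume that the poles of the given functions cluster near points $p_1,\dots,p_m$ of the closed unit disc. At $p_i$ use the coordinate
$$\frac{t-q}{h\,(1-\bar qt/R^2)},$$
in which our circle is again centred at 0. Choose $q,h\in\mathbb Q(i)$, with $h$ small, so that $p_i$ has coordinate close to 1 and the small disc lies in the unit disc. Carry out 3.4 at each $p_i$, with a unit $w_i$. The local choices do not depend on $h$.

Now let $\mathcal A$ allow fixed poles at all the $p_i$. Scale the given demands by $\varepsilon$. The constant $\beta$ is chosen after $h$.

*Mixed terms.* By partial fractions, the given tensor has components whose two factors have poles near different points $p_i,p_j$. As $h\to0$, a product of units at different points has the same principal parts as its factors.

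So circle nodes $w_i^{-1}g\,w_jg'$ of tiny weight cancel the components which are polar in both factors. Here $g,g'$ are local units whose jets span positively. The components which are polar in one factor and have fixed poles at another point are then cancelled by nodes $w_i^{-1}g/g'$ and $w_jg'g$. These create no new mixed terms outside $\mathcal B$.

Correct the volume by nodes $w_i^{\pm1}$. By (1.3), each remaining local tensor has $\mathcal D$ in $\mathcal A$, and so it is absorbed as in 3.4. The total tensor now lies in $\mathcal B$.

*Edges.* We proceed in four rounds. Kernels for sums of local functions are obtained by averaging local kernels.

1. Remove the polar part of the demand of every terminal by edges to the reservoirs. Then $\sum z\otimes s=\sum q\otimes M-T$ has its left factors in $\mathcal A$.
2. Satisfy all circle nodes by a linear kernel, using $\mathcal S$ for the polar parts and fixed spheres for the rest. A sphere receives $(\mathrm{id}\otimes\ell)(\sum z\otimes s)$, which lies in $\mathcal A$. The edges so far weigh much less than $\varepsilon$, so the demands of the variable nodes and of the given terminals keep positive means.
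3. Satisfy these demands by a linear kernel, using new circle nodes with fixed labels and twice the weight of their edges. Their total weight is $O(\varepsilon)$. The sum of $q\otimes M$ over the terminals concerned lies in $\mathcal B$, so the new demands lie in $\mathcal A$.
4. Satisfy the new circle nodes by fixed spheres.

*The stock.* Only fixed spheres now have nonzero demands. Make the volume constant by signed weights $d$ on fixed local spheres. Cancel the tensor by Lemma 3.4 with $w=1$, using units very close to 1.

Then satisfy all terminals by a signed linear kernel, using circle nodes with labels very close to 1. These receive $(\ell\otimes\mathrm{id})(0)=0$, so the network is exact.

The fixed flag nodes and these last circle nodes form the stock. Their number does not depend on $h$. A local unit is bounded on $|t|\ge1-c|h|$ and satisfies $|(t-\zeta)(g-1)|=O(|h|)$ there. So Definition 3.1 holds if we choose first $b-d$, then $h$, and then the remaining units. Dividing all weights by $\varepsilon$ completes the proof. ∎

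## 4. Approximate solutions

A quantity is *negligible* if it is $O(N^{-A})$ for every $A$.

**Proposition 4.1.** *There is $\lambda>0$ with the following property. Given $\lambda$-stocks $\mathcal N_0,\dots,\mathcal N_m$, there is $\rho_2<1$ such that for arbitrarily large $N$, and then for large $R$, there is a network as follows.*

1. *It is light, with a factor 2 to spare. Its weights are at most $N^{O(1)}$, and every $d$ is at least $N^{-O(1)}$. Its volume is constant.*
2. *Its labels are rational multiples of rational units, with zeros and poles in $|t|<\rho_2$. Their orders are at most those in the stocks. Some circle node has a nonconstant label.*
3. *It contains each stock, and all edges inside it, with weights at least $N^{-O(1)}$. Each stock has one home, the home of $\mathcal N_0$ contains the others, and there is room for one more level of homes.*
4. *Each demand is $\eta+f$, where $\eta>0$ is a negligible constant, $f(\infty)=0$, and $|f|\le\eta^4$ on $|t|=\rho_2$.*

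*Proof.* We first use labels holomorphic outside a disc, and normalize $M(\infty)=1$. In each step we leave a negligible positive constant unsatisfied in every demand. For the amplifiers, $e_0$ provides it.

*Step 1: profiles.* The function $(a(\tau)^2+\overline{a(\bar\tau)}^{\,2})/2a(0)^2$ has a first, simple, zero in $(0,1)$. Compose it with the conformal map of $|t|\geq1$ onto a thin ellipse which ends at that zero, sending $\infty$ to 0. We obtain a function $v$ with $v(\infty)=1$ whose only zero is a simple one at $t=1$.

Suppose the demand of a circle node is tiny and, after normalization, lies within a small absolute constant $\beta_0$ of $v$ or of 1. Since $(a^2)'\neq0$, the implicit function theorem lets us satisfy it exactly by the outputs of one amplifier and one conjugate amplifier. The force on each output is accommodated by $e_1$.

*Step 2: the stocks.* Give the stocks weights of order $N^{-20}$, with $\mathcal N_0$ much the heaviest, and insert small edges. Their circle nodes are handled by Step 1.

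Let a terminal have demand $q_0+f$, with $q_0$ its mean. Rescale $t$ so that $\zeta=1$, and put
$$\gamma=\exp\frac{i\pi\beta_1}{t-1+\beta_1},\qquad z_+=\frac1v+\frac fc,\qquad z_-=\frac1{v\gamma},\qquad c=A\lambda q_0 .$$
For small $\beta_1$ and large $A$, both $1/z_\pm$ are within $\beta_0/4$ of $v$. Since $\gamma(1)=-1$, the poles cancel in $q_0+f-cz_+-cz_-$. This function is $q_0(1+O(\lambda))$, and we supply it by a third circle node.

Give each of the three nodes a weight equal to a large constant times $\sup|M|$ times the weight of its edge. Then Step 1 applies to them. For small $\lambda$, Definition 3.1(3) shows that the stock satisfies Definition 1.2(2).

All labels are now holomorphic and nonzero on some region $|t|\ge\rho_1$ with $\rho_1<1$. Fix $\rho_2\in(\rho_1,1)$. Add the conjugate of the whole network. Then add its rotations $t\mapsto\zeta t$ by all $n$-th roots of unity, where $n=\lceil(\log N)^4\rceil$. The circle nodes introduced so far form $Z_1$.

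*Step 3: the clouds.* Satisfy each cloud terminal by one circle node, whose weight is twice that of its edge. These nodes form $Z_c$, and $|Z_c|\asymp N/\log N$.

Rescale so that $\rho_1=1$. Up to rotation there are boundedly many such nodes $p$, with labels and demands
$$z_p=1+\sum_jz_{pj}t^{-j},\qquad s_p=W_p+\sum_js_{pj}t^{-j}.$$
Here $W_p\asymp W=N(\log N)^{-5}$, and $z_{pj}$ and $s_{pj}/W$ are $O(N^{-1/4})$.

We satisfy them by copies of $SU(4)/T^3$, whose normal metric is a degenerate critical point, cf. [La]. Let $x_{12}=x_{34}=x$, and let the other four labels equal $y$. The Ricci eigenvalues are $(4+2x^2/y^2)/x$ and $(8-2x/y)/y$. The second divided by the first is
$$1-\frac{2(x-y)^2}{x^2+2y^2}.$$

Take as terminals the squares of $(1,-1,0,0)$, $(0,0,1,-1)$ and $(1,1,0,0)$. Keep the first two demands equal to $\theta d/4$, with $\theta$ small. Near $x=y=6$, the third demand is then a function of its label, with a nondegenerate maximum of value about $\theta d/2$. At distance $O(\theta)$ from the maximum, its logarithmic slope takes any prescribed value near $-1/16$. The inverse function is holomorphic on a disc of relative radius of order $\theta$.

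Let $n'=\lfloor\sqrt n/2\rfloor$ and $\beta=N^{-1/8}$. For each $j\le n'$ take such a node, with $b=d=W(\log N)^{20}$ and third demand $W'(1-\kappa\beta t^{-j})$. Choose the slope $-\kappa$, so that its label is $1+\beta t^{-j}+\cdots$, a power series in $t^{-j}$. Take also a circle node of weight $W$ with $1/z=1+\beta t^{-j}/4$. Include all rotations.

Join the rotation $\zeta'$ of the flag node to the rotation $\zeta$ of $z_p$, and to that of $z$, by edges of weights
$$\frac1n\Big(\frac{W_p}{n'}+\frac2\beta\operatorname{Re}\big(s_{pj}(\zeta'/\zeta)^j\big)\Big),\qquad \frac Wn\Big(1+\tfrac12\operatorname{Re}(\zeta'/\zeta)^j\Big).$$
These weights are positive. Summing over roots of unity shows that the circle nodes receive the right coefficients up to order $n'$. The flag node receives
$$W+\sum_p\frac{W_p}{n'}+\Big(\frac1\beta\sum_p\bar s_{pj}z_{pj}-\frac{W\beta}{16}\Big)t^{-j}.$$
The sum is real, because conjugates were included. This determines $W'\sim W$ and $\kappa\sim1/16$.

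Join the first two terminals of all these nodes to one constant circle node. All remaining errors involve only powers $t^{-j}$ with $j>n'$. So they are negligible on $|t|=\rho_2$. The new flag nodes have the largest home.

*Step 4: rational labels and volume.* By Runge's theorem, approximate all labels outside the original stocks by rational multiples of rational units with distinct simple zeros and poles. Keep the symmetry of each node, and take $R$ large.

For each rotation orbit of labels, the product of its $n$ members is constant up to a negligible error. Add a node labelled by the inverse of this product, with the weight which cancels the orbit in the volume. For a label of a flag node, use a sphere with its own home. For a circle label, use a circle node joined to a heavy constant sphere.

The volume is now exactly constant. Choosing the unsatisfied constants larger than the fifth root of the errors gives (4). ∎

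## 5. Proof of the Main Theorem

**5.1. Splitting an error.**

**Lemma 5.1.** *For every $\mu\geq2$ there is $k$ with the following property. Let $\rho<1$. Let $f$ be rational, with $f(\infty)=0$ and with poles of order at most $\mu$ at points of $\mathbb Q(i)$ in $|t|<\rho$.*

*Then $f$ is a finite sum $\sum\alpha_if_i$ with $\alpha_i>0$. Each $f_i$ has mean 0, size at most 1, degree at most $k$, and poles at points of $\mathbb Q(i)$ in $|t|<\rho$. Moreover,*
$$\sum\alpha_i^{1/3}\le C\max_{|t|=\rho}|f|^{1/3}.$$

*Proof.* Consider the functions $\varphi_c=\prod_{j\le i}(t-c_j)^{-1}$ with $i\le\mu+1$. Let $\ell$ be a complex linear functional with $|\ell(\varphi_c)|\le1$ for all of them.

The function $\phi(c)=\ell((t-c)^{-1})$ has bounded first and second divided differences. So it extends to a holomorphic function on the disc, bounded by 1. Since $\ell(\varphi_c)$ is Lipschitz in $c$ for $i\le\mu$, multiple poles give the derivatives of $\phi$. Hence
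$$\ell(f)=\frac1{2\pi i}\oint f\phi\,dt.$$
By the Hahn–Banach theorem, $f$ is a combination of the $\varphi_c$ whose coefficients have $\ell^1$-norm at most $2\max|f|$.

Now partition the space of parameters $c$ into dyadic cells. Let $\varphi_{c,l}$ be the Taylor polynomial in $c$, of order $p=6\mu+9$, at a rational point of the cell of level $l$ containing $c$.

The differences $\varphi_{c,l}-\varphi_{c,l-1}$ have size $O(2^{-pl})$. Those belonging to one cell add up to a single function of bounded degree. There are $O(4^{(\mu+1)l})$ cells, so the cube roots of the sizes are summable over $l$. For large $l$, the finitely many remainders $\varphi_c-\varphi_{c,l}$ are as small as we please. ∎

**Lemma 5.2.** *Let $f$ be one of the functions $f_i$, let $\beta$ be small, and let $p\in\{1,2\}$. For large $R$, the function $1+\beta f$ is a positive combination of boundedly many powers $g^p$ of rational units. These units have degree at most $k$, zeros and poles in $|t|<1$, and $g=1+O(\beta)$.*

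*Proof.* Let $E$ be the polar divisor of $f$. At $R=\infty$, take $g=1+\beta f$ if $p=1$, and $g=1+\frac12(1\pm i)\beta f$ if $p=2$. Perturb these by $O(\beta)$ in $L(E)$, as in Lemma 3.3(2). The convex hull then contains a ball of radius $c\beta^p$ about $1+\beta f$ among the functions of mean 1 in $L(pE)$.

This ball absorbs both the error $O(\beta^2R^{-2})$ and the passage to rational zeros. The zeros are close to the poles. ∎

**5.2. The construction.** Take $\lambda$ from Proposition 4.1 and $\mu_0$ from Proposition 3.2. Apply Lemma 5.1 with $\mu=5\mu_0$. Then apply Proposition 3.2 with a sufficiently large multiple of the resulting $k$. This gives $\beta$ and stocks $\mathcal N_1,\dots,\mathcal N_m$.

Let $\mathcal N_0$ consist of a constant circle node and spheres with units close to 1. We choose their labels $M_l$ to span a space containing $1,\operatorname{Re}y,\operatorname{Im}y$, and to satisfy $\sum\pi_lM_l=1$ with $\pi_l>0$.

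Take the network of Proposition 4.1. Its demands have poles of order at most $\mu$. Let $K$ be a sufficiently large power of $N$.

*Step 1: terminals.* By Lemma 5.1, the demand of each terminal is
$$\sum\alpha_i^{2/3}\big(1+\alpha_i^{1/3}f_i\big),$$
where $\sum\alpha_i^{1/3}$ is negligible. One term, with $f_i=0$, takes the remaining constant.

Supply each term by circle nodes, using Lemma 5.2 with $p=1$. Give these nodes the weight $K\alpha_i^{1/3}$. Put them in the home of the flag node, or in $Z_c$ for a cloud terminal. For each of them, add a circle node with the inverse label and the same weight.

Each new demand has mean about $K\alpha_i^{1/3}$ and variable part $O(K\alpha_i^{2/3})$.

*Step 2: circle nodes.* By Lemma 5.1, the demand of each circle node is now
$$c_0+\sum\alpha_j^{1/2}\big(1+\alpha_j^{1/2}f_j\big),\qquad c_0>0.$$
The sum of all the $c_0$ and $\alpha_j^{1/2}$ is negligible.

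Supply each term by spheres, using Lemma 5.2 with $p=2$. Add the spheres with the inverse units. Give all of these spheres the largest home and $d=K$.

The volume is still constant, and only the new spheres have nonzero demands. Their labels are negligibly close to 1, and the variable parts of their demands have a negligible sum.

Fix a small constant $\beta'$. Choose $b-d$ negligible, but large compared with these variable parts. By Lemma 5.1 the tensor is then
$$T=\sum\alpha_i\,q_i\otimes M^{(i)},\qquad \alpha_i>0,$$
where each summand is a part of the demand of one sphere. The functions $q_i$ and $M^{(i)}$ have bounded degree and are within $\beta'$ of 1, and $\sum\alpha_i$ is negligible.

*Step 3: completion.* By (1.4) we can write
$$\mathsf S\mathcal D(q_i\otimes M^{(i)})=\sum_l\pi_lh_{il}\otimes M_l,$$
where $h_{il}=O(\beta')$ depends linearly on the left side. Since $\mathcal DT=0$, we have $\sum_i\alpha_ih_{il}=0$.

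For small $\beta'$, Proposition 3.2 applies to the terminal $(q_i,M^{(i)})$ together with the terminals $(\pi_l(1-h_{il}),M_l)$ of $\mathcal N_0$. Add the resulting networks with coefficients $\alpha_i$. The new circle nodes of each of them form a home inside the home of its stock.

The $l$-th sphere of $\mathcal N_0$ receives in total the constant $\pi_l\sum\alpha_i$. Lower its edge to the constant circle node by this amount, and lower the weight of that node by $\sum\alpha_i$.

The network is now exact. All negative changes are negligible and occur at weights of size at least $N^{-O(1)}$, so all weights are positive. The added circle nodes have negligible total weight, so the network is light.

With the labels fixed, exactness is a linear system in the weights with rational coefficients. We may therefore take the weights rational. Theorem 1.3 gives $G/H$ and a real-analytic circle of Einstein metrics $g_t$.

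**5.3. The metrics are not all isometric.** Suppose that the $g_t$ fall into countably many isometry classes. The torus acts isometrically along the fibres. For a character $\chi$ of the torus, consider the lowest Laplace eigenvalue on functions of weight $m\chi$. It is continuous in $t$ and takes countably many values, so it is constant.

This eigenvalue is $m^2|\chi|_t^2+O(m)$. The error term is the lowest eigenvalue of the connection Laplacian on the $m$-th power of a line bundle over the base. Hence $|\chi|_t$ is constant for every $\chi$, and so all circle labels are constant. This contradicts Proposition 4.1(2), and completes the proof of the Main Theorem. ∎

## References

[AP] D. V. Alekseevsky, A. M. Perelomov, *Invariant Kähler–Einstein metrics on compact homogeneous spaces*, Funct. Anal. Appl. 20 (1986).

[Ar] A. Arvanitoyeorgos, *New invariant Einstein metrics on generalized flag manifolds*, Trans. Amer. Math. Soc. 337 (1993).

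[Be] A. L. Besse, *Einstein Manifolds*, Springer, 1987.

[BF] R. G. Bettiol, H. Friedman, *Counting homogeneous Einstein metrics*, arXiv:2509.09830.

[BK] C. Böhm, M. M. Kerr, *Homogeneous Einstein metrics and butterflies*, arXiv:2107.06609.

[BWZ] C. Böhm, M. Wang, W. Ziller, *A variational approach for compact homogeneous Einstein manifolds*, Geom. Funct. Anal. 14 (2004).

[CM] M. Cuntz, B. Mühlherr, *A classification of generalized root systems*, arXiv:2404.00278.

[DF] I. Dimitrov, R. Fioresi, *Generalized root systems*, arXiv:2308.06852.

[G1] M. M. Graev, *T-root systems of exceptional flag manifolds. Classification and invariants*, arXiv:1305.0950.

[G2] M. M. Graev, *On the compactness of the set of invariant Einstein metrics*, arXiv:1207.3034.

[Ko] B. Kostant, *Root systems for Levi factors and Borel–de Siebenthal theory*, in: Symmetry and Spaces, Birkhäuser, 2010.

[La] J. Lauret, *On the stability of homogeneous Einstein manifolds*, arXiv:2105.06336.

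[WZ] M. Wang, W. Ziller, *Einstein metrics on principal torus bundles*, J. Differential Geom. 31 (1990).
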